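\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.5cm,right=2.5cm,top=2cm,bottom=2cm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Skep}{\operatorname{Skep}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\ti}{\widetilde}

\title{Root Skeps: A Symmetric Littlewood--Richardson Rule\\ for Every Simple Lie Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

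\begin{abstract}
Speyer's skeps, and the skew skeps of Le and Nguyen, compute Littlewood--Richardson coefficients while treating the two factors almost symmetrically. We introduce root skeps, which compute tensor product multiplicities for every simple Lie algebra. Their defining inequalities are read directly from the Cartan matrix, and exchanging the two factors is multiplication by $-1$. The rule extends to affine Lie algebras and, in simply laced finite types, to any number of extra Kirillov--Reshetikhin factors. We deduce a Schur log-concavity inequality in all simply laced finite types, which contains infinite families of cases of the Chari--Fourier--Sagaki conjecture for $E_6$ and $E_7$. We also obtain uniform rules for Levi branching, for symmetric and exterior squares, and for Horn's problem.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Skeps beyond type A}

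Let $\g$ be a complex simple Lie algebra with simple roots $\alpha_i$ and fundamental weights $\omega_i$, for $i\in I$. Fix a positive definite invariant form, and put $d_i=(\alpha_i,\alpha_i)/2$ and $\lambda_i=\langle\lambda,\alpha_i^\vee\rangle$. For dominant weights $\lambda,\mu,\nu$, let $c_{\lambda,\mu}^\nu$ be the multiplicity of $V_\nu$ in $V_\lambda\otimes V_\mu$. The following conjecture is due to Lam--Postnikov--Pylyavskyy in type A (see \cite{DP07}) and to Chari--Fourier--Sagaki in general.

\begin{conjecture}[\cite{CFS14}]\label{conj}
Let $\lambda,\mu,\ti\lambda,\ti\mu$ be dominant weights with $\lambda+\mu=\ti\lambda+\ti\mu$. If $|\langle\ti\lambda-\ti\mu,\alpha^\vee\rangle|\le|\langle\lambda-\mu,\alpha^\vee\rangle|$ for all roots $\alpha$, then $V_\lambda\otimes V_\mu$ embeds in $V_{\ti\lambda}\otimes V_{\ti\mu}$.
\end{conjecture}

Speyer \cite{Spe26} proved it in type A with a new Littlewood--Richardson rule, the \textit{skep}, and Le--Nguyen \cite{LN26} extended both the rule and the inequality to skew shapes. A skep has two halves. The boundary of the first half records only $\nu$ and $\lambda+\mu$. Once it is fixed, the second halves are the lattice points of a polytope, and a change of the second half alone exchanges $\lambda$ and $\mu$.

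Skeps are built from hives \cite{KT99} and the octahedron recurrence, so they belong to type A. The classical rules in other types \cite{Lit94,BZ01,Kam10} use paths, trails in fundamental representations, or tropical Pl\"ucker relations. Our main result is a rule with the structure of skeps, given by the same two families of inequalities in every type.

A \textit{frame} $F$ is a tuple of partitions indexed by $I$, which we regard as a collection of \textit{rows}. A row $s$ has a color $c(s)\in I$ and a length $k_s\ge1$. We write $\alpha_s,d_s,\lambda_s$ for $\alpha_{c(s)},d_{c(s)},\lambda_{c(s)}$. The \textit{size} of $F$ is $\sum_s k_s\alpha_s$. Put
\[
Q_{st}=(\alpha_s,\alpha_t)\min(k_s,k_t),\qquad p_s=-\frac1{d_s}\sum_{t\in F}Q_{st}.
\]
When rows carry labels, we do not distinguish labelings that differ by permuting rows of the same color and length.

\begin{thm}\label{thm:main}
For every simple Lie algebra, $c_{\lambda,\mu}^\nu$ is the number of frames $F$ of size $\lambda+\mu-\nu$ with integer labels $z_s\equiv p_s\pmod 2$ such that
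\begin{align}
\Big|\sum_{s\in S}d_sz_s\Big|&\le-\sum_{s\in S,\ t\notin S}Q_{st}&&\text{for all $S\subseteq F$},\label{eq:cut}\\
|z_s+\lambda_s-\mu_s|&\le\lambda_s+\mu_s+p_s&&\text{for all $s\in F$}.\label{eq:box}
\end{align}
\end{thm}

We call a labeled frame satisfying the parity condition and \eqref{eq:cut} a \textit{root skep}. The frame plays the role of Speyer's first half. For a fixed frame, \eqref{eq:cut} is a centrally symmetric polytope, and \eqref{eq:box} is a box whose shape depends only on $\lambda+\mu$ and whose center is given by $\mu-\lambda$. The identity $c_{\lambda,\mu}^\nu=c_{\mu,\lambda}^\nu$ is the map $z\mapsto-z$.

Labeled frames are the rigged configurations of Kerov--Kirillov--Reshetikhin \cite{KKR88}. Schilling \cite{Sch06} defined crystal operators on them. The closest earlier work is by Salisbury--Scrimshaw \cite{SS15,SS18}. They showed that the configurations generated from the empty one by these operators form the crystal $B(\infty)$, and that exchanging riggings with coriggings is Kashiwara's involution. That set is defined recursively, and as far as we know it had been described directly only in type A \cite{HL17}. The new content of Theorem \ref{thm:main} is that in every finite type the set is cut out by \eqref{eq:cut}.

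\subsection{Affine Lie algebras}

The inequalities make sense for an affine Lie algebra, with $V_\lambda$ the integrable highest weight module. They then count multiplicities together with one free boson. Let $\delta$ be the minimal positive imaginary root, and let $\operatorname{par}(n)$ be the number of partitions of $n$.

\begin{thm}\label{thm:affine}
For every affine Lie algebra, twisted or not, the number of labeled frames in Theorem \ref{thm:main} is $\sum_{n\ge0}\operatorname{par}(n)\,c_{\lambda,\mu}^{\nu+n\delta}$.
\end{thm}

\subsection{More than two factors}

Le--Nguyen ask for rules for products of more than two factors \cite[Section 6]{LN26}. Let $W_r^{(i)}$ be the Kirillov--Reshetikhin module of highest weight $r\omega_i$, viewed as a $\g$-module. In type A, its character is a rectangular Schur function. For a multiset $L$ of pairs $(i,r)$, Definition \ref{def:skep} gives a set $\Skep_{\lambda,\mu}^\nu(L)$, which for $L=\emptyset$ is the set in Theorem \ref{thm:main}.

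\begin{thm}\label{thm:KR}
Let $\g$ be simple and simply laced. The multiplicity of $V_\nu$ in
\[
V_\lambda\otimes V_\mu\otimes\bigotimes_{(i,r)\in L}W_r^{(i)}
\]
is $|\Skep_{\lambda,\mu}^\nu(L)|$.
\end{thm}

This rule is visibly symmetric in $\lambda,\mu$ and in the remaining factors. For $\lambda=\mu=0$ it is the fermionic formula \cite{Nak03,DFK08}, which our proof uses.

\subsection{Schur log-concavity}

For a dominant weight $\mu$, put $W(\mu)=\bigotimes_iW^{(i)}_{\mu_i}$. An explicit injection of root skeps gives the following inequality.

\begin{thm}\label{thm:log}
Let $\g$ be simple and simply laced, and let $\lambda,\mu,\xi$ be dominant weights such that $\lambda_i\ge\mu_i$ whenever $\xi_i>0$. Then $V_{\lambda+\xi}\otimes W(\mu)$ embeds in $V_\lambda\otimes W(\mu+\xi)$.
\end{thm}

In simply laced types, $W_r^{(i)}=V_{r\omega_i}$ when $\omega_i$ is minuscule. This gives cases of Conjecture \ref{conj}, including cases for $E_6$ and $E_7$.

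\begin{cor}\label{cor:minuscule}
Let $\g$ be simple and simply laced, let $\omega_i$ be minuscule, and let $a,b\ge0$. If $\lambda$ is dominant and $\lambda_i\ge b$, then $V_{\lambda+a\omega_i}\otimes V_{b\omega_i}$ embeds in $V_\lambda\otimes V_{(a+b)\omega_i}$.
\end{cor}

Chari--Fourier--Sagaki \cite{CFS14} proved this when $\lambda$ is also a multiple of $\omega_i$. Fourier--Hernandez \cite{FH14} proved the analogous inequality when all factors are Kirillov--Reshetikhin modules for one node. We do not prove Conjecture \ref{conj} in general; see Section \ref{sec:final}.

\subsection{Branching, squares, and Horn's problem}

Section \ref{sec:app} contains three more consequences for every simple Lie algebra. Corollary \ref{cor:levi} computes restrictions to Levi subalgebras, the analogue of skew Schur expansions. Corollary \ref{cor:square} decomposes $S^2V_\lambda$ and $\Lambda^2V_\lambda$, as Carr\'e--Leclerc \cite{CL95} did in type A. Corollary \ref{cor:horn} shows that real root skeps form a convex cone that projects onto the Horn cone, as real hives do in type A.

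\section{Rigged configurations and root skeps}

In Sections 2 and 3, $\g$ is of finite or affine type. The invariant form is then positive semidefinite on the root lattice, with radical $0$ or $\ZZ\delta$.

\subsection{Rigged configurations}

For a set $S$ of rows and $h\ge1$, put
\[
\gamma_h(S)=\sum_{s\in S,\ k_s\ge h}\alpha_s,\qquad
q(S)=\frac12\sum_{s,t\in S}Q_{st}=\frac12\sum_{h\ge1}\big(\gamma_h(S),\gamma_h(S)\big)\ge0.
\]
For a finite multiset $L$ of pairs $(i,r)\in I\times\ZZ_{\ge0}$, put $L_i(k)=\sum_{(i,r)\in L}\min(k,r)$. The \textit{vacancy numbers} of a frame $F$ are
\[
p_i(k)=L_i(k)-\sum_{t\in F}\langle\alpha_t,\alpha_i^\vee\rangle\min(k,k_t)\qquad(k\ge0).
\]

\begin{definition}
An \textit{$L$-rigged configuration} is a frame with two integers $x_s,y_s$ on each row, such that $x_s+y_s=p_{c(s)}(k_s)$.
\end{definition}

It is convenient to give each color an unlimited supply of \textit{empty rows}, with $k=x=y=0$. They affect none of our formulas. An \textit{$i$-row} is a row of color $i$, possibly empty. An \textit{$i$-gap} is a closed interval between two consecutive lengths of $i$-rows, or the ray starting at the largest length. The following fact is immediate from the definition of $p_i$.
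\begin{equation}\label{eq:concave}
\text{The function $p_i$ is concave on each $i$-gap, and is eventually constant.}
\end{equation}
In particular, $p_i$ is weakly increasing on the unbounded gap.

\subsection{Root skeps}

For a set $S$ of rows, define the \textit{energies}
\[
E(S)=q(S)+\sum_{s\in S}d_sx_s,\qquad E^*(S)=q(S)+\sum_{s\in S}d_sy_s.
\]

\begin{definition}\label{def:skep}
An \textit{$L$-skep} is an $L$-rigged configuration with $E(S)\ge0$ and $E^*(S)\ge0$ for all $S\subseteq F$. Let $\Skep_{\lambda,\mu}^\nu(L)$ be the set of $L$-skeps of size $\lambda+\mu+\sum_{(i,r)\in L}r\omega_i-\nu$ such that
\[
x_s\ge-\lambda_s\quad\text{and}\quad y_s\ge-\mu_s\qquad\text{for all $s$}.
\]
We omit $L$ when it is empty.
\end{definition}

Taking $S=\{s\}$ shows that every $L$-skep satisfies
\begin{equation}\label{eq:single}
x_s\ge-k_s.
\end{equation}

For $L=\emptyset$, this definition agrees with the introduction. Indeed, put $z_s=x_s-y_s$, and let $\cut(S)$ be the right side of \eqref{eq:cut}. Since $2x_s=p_s+z_s$ and $2y_s=p_s-z_s$, we have
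\[
2E(S)=\cut(S)+\sum_{s\in S}d_sz_s,\qquad 2E^*(S)=\cut(S)-\sum_{s\in S}d_sz_s,
\]
and the two bounds on $x_s,y_s$ become \eqref{eq:box}.

\begin{example}
We redo the running example of \cite{LN26}. In type $A_3$, take the partitions $\lambda=(2,1,1)$, $\mu=(4,2,1,1)$ and $\nu=(5,3,2,2)$. As weights, $\lambda=\omega_1+\omega_3$, $\mu=2\omega_1+\omega_2$, and $\lambda+\mu-\nu=\alpha_1+\alpha_2+\alpha_3$. There is one frame, with $(p_s)=(-1,0,-1)$. By \eqref{eq:cut}, we have $z_1,z_3\in\{\pm1\}$ and $z_2=-z_1-z_3$. The box is
\[
|z_1-1|\le2,\qquad|z_2-1|\le1,\qquad|z_3+1|\le0.
\]
The solutions are $(1,0,-1)$ and $(-1,2,-1)$, so $c_{\lambda,\mu}^\nu=2$.
\end{example}

\begin{example}\label{ex:D4}
In type $D_4$, take $\lambda=\mu=\rho=\sum_i\omega_i$ and $\nu=2\rho-\theta$, where $\theta$ is the highest root. Each of the three leaves of the Dynkin diagram has one row of length $1$. The central partition is $(2)$ or $(1,1)$. The labels are as follows.
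\[
\begin{array}{c|c|c|c}
\text{central partition}&\text{central labels}&\text{leaf labels, in any order}&\text{number}\\\hline
(2)&\pm(1)&\pm(1,-1,-1)&6\\
(1,1)&\pm(1,1)&\pm(-2,0,0)&6\\
(1,1)&(1,-1)&(0,0,0)&1
\end{array}
\]
Thus $c_{\rho,\rho}^{2\rho-\theta}=13$.
\end{example}

\begin{example}
In type $A_1^{(1)}$, take $\lambda=\mu=\Lambda_0$ and $\nu=2\Lambda_0-\delta$. There are two rows, and the only solution is $z=(0,0)$. This agrees with Theorem \ref{thm:affine}, since $c_{\lambda,\mu}^\nu=0$ and $c_{\lambda,\mu}^{\nu+\delta}=1$.
\end{example}

We will treat $E$ and $E^*$ at the same time. For any multiset $M$ of pairs, put
\[
E_M(S)=E(S)-\sum_{s\in S}d_sM_{c(s)}(k_s).
\]

\begin{lemma}\label{lem:complement}
An $L$-rigged configuration is an $L$-skep if and only if $\min_SE(S)=0$ and $\min_SE_L(S)=E_L(F)$.
\end{lemma}

\begin{proof}
Let $T=F\setminus S$. We have
\[
\sum_{s\in T}d_sy_s=\sum_{s\in T}d_s\big(L_{c(s)}(k_s)-x_s\big)-\sum_{s\in T,\ t\in F}Q_{st},
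\qquad q(T)-\sum_{s\in T,\ t\in F}Q_{st}=q(S)-q(F).
\]
Hence $E^*(T)=E_L(S)-E_L(F)$. Since $E(\emptyset)=0$, the lemma follows.
\end{proof}

\section{The crystal of root skeps}

\subsection{Operators}

We recall Schilling's operators \cite{Sch06}. For a rigged configuration $b$ and a color $a$, let
\[
\eps_a(b)=-\min\{x_s: s\text{ is an $a$-row}\}.
\]
This is nonnegative because of the empty rows. Call an $a$-row \textit{$x$-low} if it attains the minimum.

\begin{definition}\label{def:f}
Let $s$ be a longest $x$-low $a$-row of $b$, and let $\ell\ge0$ be its length. The configuration $f_ab$ is obtained as follows:
\begin{enumerate}
\item increase the length of $s$ by $1$, and decrease $x_s$ by $1$;
\item for every other row $t$ with $k_t>\ell$, replace $x_t$ by $x_t-\langle\alpha_a,\alpha_t^\vee\rangle$;
\item recompute the labels $y$ from the new vacancy numbers.
\end{enumerate}
We say that $f_a$ \textit{acts on} $s$. The labels $y_t$ with $t\ne s$ do not change.
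\end{definition}

The $a$-rows longer than $s$ have $x_t\ge x_s+1$, and these labels drop by $2$. So $\eps_a(f_ab)=\eps_a(b)+1$, and $s$ is a shortest $x$-low $a$-row of $f_ab$. In particular, $f_a$ is injective.

Conversely, let $b$ be an $L$-skep with $\eps_a(b)>0$, and let $s$ be a shortest $x$-low $a$-row. Define $e_ab$ by reversing Definition \ref{def:f} at $s$. If $k_s=1$, then $x_s=-1$ by \eqref{eq:single}, so $s$ does become an empty row. In $e_ab$ the row $s$ is a longest $x$-low $a$-row, so $f_ae_ab=b$. We set $e_ab=0$ if $\eps_a(b)=0$.

Exchanging $x$ and $y$ defines $y$-low rows and $\eps_a^*,f_a^*,e_a^*$.

\subsection{The exchange lemma}

The following lemma is the main step of the paper. In type A, minima of such energies appear as the ultradiscrete tau functions of Kuniba--Sakamoto--Yamada \cite{KSY07}.

\begin{lemma}\label{lem:exchange}
Suppose that $f_a$ acts on a row $s$ of length $\ell$ in $b$. Let $M$ be any multiset of pairs, and let $m_h$ be the number of $(a,r)\in M$ with $r\ge h$. Write $E_M$ and $E'_M$ for the energies of $b$ and $f_ab$. Then
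\[
\min_SE'_M(S)=\min_SE_M(S)-d_am_{\ell+1},\qquad E'_M(F)=E_M(F)-d_am_{\ell+1}.
\]
\end{lemma}

\begin{proof}
We count $s$ as a row of $F$ even if $\ell=0$. Put $G(S)=E'_M(S)+d_am_{\ell+1}$ and
\[
n_h(S)=\langle\gamma_h(S),\alpha_a^\vee\rangle-m_h,
\]
computed in $b$. Step 2 of Definition \ref{def:f} lowers $E_M(S)$ by $(\gamma_{\ell+1}(S),\alpha_a)$. If $s\in S$, step 1 raises $q(S)$ by $(\gamma_{\ell+1}(S),\alpha_a)+d_a$ and lowers the other terms by $d_a+d_am_{\ell+1}$. Therefore
\begin{equation}\label{eq:G}
G(S)=\begin{cases}E_M(S)&\text{if }s\in S,\\ E_M(S)-d_an_{\ell+1}(S)&\text{if }s\notin S.\end{cases}
\end{equation}
This gives the second formula. It remains to show that $\min G=\min E_M$.

We use two observations. First, $n_h(S)\le n_{h+1}(S)$ unless $S$ has an $a$-row of length $h$. This holds because $m_h$ decreases and $\langle\alpha_i,\alpha_a^\vee\rangle\le0$ for $i\ne a$. Second, with the labels $x$ fixed, adding $\alpha_a$ to $\gamma_h(S)$ changes $E_M(S)$ by $d_a(n_h(S)+1)$, and subtracting $\alpha_a$ changes it by $-d_a(n_h(S)-1)$.

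Let $s\notin S$, and put $n=n_{\ell+1}(S)$.

\textbf{The case $n>0$:} Then $S$ has an $a$-row longer than $\ell$. Let $t$ be a shortest one, and let $S'$ be $S$ with $t$ replaced by $s$. By the choice of $s$, we have $x_t\ge x_s+1$. By the choice of $t$, we have $n_h(S)\ge n$ for $\ell<h\le k_t$. Thus
\[
E_M(S')-E_M(S)=d_a(x_s-x_t)-d_a\sum_{h=\ell+1}^{k_t}(n_h(S)-1)\le-d_an.
\]
So $G(S)\ge E_M(S')$. For all other sets, \eqref{eq:G} gives $G(S)\ge E_M(S)$. Hence $\min G\ge\min E_M$.

\textbf{The case $n<0$:} Let $t$ be a longest $a$-row of $S$ with $k_t\le\ell$. If there is none, add a new empty row to $S$ and call it $t$. Again let $S'$ be $S$ with $t$ replaced by $s$. We have $x_t\ge x_s$, and $n_h(S)\le n\le-1$ for $k_t<h\le\ell$. Thus
\[
E_M(S')-E_M(S)=d_a(x_s-x_t)+d_a\sum_{h=k_t+1}^{\ell}(n_h(S)+1)\le0.
\]
So $G(S')=E_M(S')\le E_M(S)$. For all other sets, \eqref{eq:G} gives $G(S)\le E_M(S)$. Hence $\min G\le\min E_M$.
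\end{proof}

\begin{cor}\label{cor:closed}
The operators $f_a,f_a^*$ send $L$-skeps to $L$-skeps. So do $e_a,e_a^*$ whenever the result is nonzero.
\end{cor}

\begin{proof}
Apply Lemma \ref{lem:exchange} with $M=\emptyset$ and with $M=L$. By Lemma \ref{lem:complement}, an $L$-rigged configuration $b$ is an $L$-skep if and only if $f_ab$ is. The definition of an $L$-skep is symmetric in $x$ and $y$, so the same holds for $f_a^*$.
\end{proof}

\subsection{Identification with $B(\infty)$}

In this subsection $L=\emptyset$. Let $\wt(b)$ be minus the size of $b$, and put
\[
\kappa_a(b)=\eps_a(b)+\eps_a^*(b)+\langle\wt(b),\alpha_a^\vee\rangle.
\]
We use the following form of the Kashiwara--Saito characterization \cite{KS97}.

\begin{thm}[{\cite[Proposition 1.4]{TW16}}]\label{thm:TW}
Let a set $B$ carry two crystal structures $(e_a,f_a)$ and $(e_a^*,f_a^*)$ with the same weight function. Assume that both are highest weight crystals with the same highest element, of weight $0$, and that $\eps_a,\eps_a^*$ count how many times $e_a,e_a^*$ can be applied. Assume that $f_a,f_a^*$ never vanish, that $\kappa_a\ge0$, and that for all $b\in B$:
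\begin{enumerate}
\item[(a)] $f_af_{a'}^*b=f_{a'}^*f_ab$ if $a\ne a'$;
\item[(b)] $f_ab=f_a^*b$ if $\kappa_a(b)=0$;
\item[(c)] $\eps_a^*(f_ab)=\eps_a^*(b)$ and $\eps_a(f_a^*b)=\eps_a(b)$ if $\kappa_a(b)\ge1$;
\item[(d)] $f_af_a^*b=f_a^*f_ab$ if $\kappa_a(b)\ge2$.
\end{enumerate}
Then $B\cong B(\infty)$, and the second structure is the twist of the first by Kashiwara's involution $*$.
\end{thm}

Salisbury--Scrimshaw \cite{SS18} checked these conditions for the configurations generated from the empty one. In affine type we need other components too, so we include the verification.

\begin{lemma}\label{lem:bicrystal}
Every root skep $b$ satisfies $\kappa_a(b)\ge0$ and (a)--(d).
\end{lemma}

\begin{proof}
We begin with a remark.
\begin{itemize}
\item[(P)] Suppose that there are distinct rows $s,t$ such that, in either order, $f_a$ acts on $s$ and $f_{a'}^*$ acts on $t$. Then the two operators commute on $b$.
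\end{itemize}
Indeed, both orders give the same frame, lower $x_s$ and $y_t$ by $1$, and change each remaining $x_u$ as in step 2 for $f_a$ alone. These data determine the result. If $a\ne a'$, neither operator changes the data from which the other selects its row. So (P) proves (a).

Now fix $a$ and drop it from $f,f^*,\eps,\eps^*,\kappa$. Put $R(k)=p_a(k)+\eps+\eps^*$, so that $R(k)=\kappa$ for large $k$. For an $a$-row $t$,
\[
R(k_t)=(x_t+\eps)+(y_t+\eps^*)
\]
is a sum of two nonnegative integers. It vanishes exactly when $t$ is both $x$-low and $y$-low. By \eqref{eq:concave}, $R\ge0$ everywhere, so $\kappa\ge0$. Also, if $R$ vanishes at an interior point of an $a$-gap, then it vanishes on that gap. For $k\ge1$,
\begin{equation}\label{eq:second}
R(k+1)-2R(k)+R(k-1)=2N(k)-N'(k).
\end{equation}
Here $N(k)$ is the number of $a$-rows of length $k$. The integer $N'(k)\ge0$ vanishes exactly when no row of length $k$ has a color adjacent to $a$. Finally, if $f$ acts on a row $s$ of length $\ell$, then its new label $y_s'$ satisfies
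\begin{equation}\label{eq:newy}
y_s'+\eps^*=R(\ell+1)-1.
\end{equation}

\textbf{Proof of (b):} Let $s$ be a longest $a$-row. Then $R=0$ on $[k_s,\infty)$, so both operators act on $s$, and $N'(k)=0$ for $k>k_s$. Both give $s$ the labels $(-\eps-1,-\eps^*-1)$ and change no other label.

\textbf{Proof of (c):} By symmetry it is enough to treat $f$. Let it act on $s$, of length $\ell$. Suppose that $R(\ell+1)=0$. Then either an $a$-row has length $\ell+1$, or $R$ vanishes on the gap around $\ell+1$, which is bounded since $\kappa\ge1$. Either way some $x$-low row is longer than $s$, a contradiction. So $R(\ell+1)\ge1$, and \eqref{eq:newy} gives $\eps^*(fb)\le\eps^*$.

Strict inequality would require that $s$ is the only $y$-low row and that $R(\ell+1)\ge2$. Then $\ell\ge1$, $R(\ell)=0$ and $N(\ell)=1$, so \eqref{eq:second} gives $R(\ell-1)=0$. Hence $R$ vanishes at the length of the next shorter $a$-row. That row is $y$-low, a contradiction.

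\textbf{Proof of (d):} Let $f$ act on $s$ and $f^*$ act on $t$ in $b$. By symmetry, assume that $\ell=k_s\ge k_t$. Rows of color $a$ longer than $\ell$ are neither $x$-low nor $y$-low, so $R\ge2$ at their lengths. Also $R\ge2$ at infinity. By concavity,
\begin{equation}\label{eq:O}
\text{if $k>\ell$ and $R(k)\le1$, then $N(k)=0$ and $R(k)>R(k-1)$.}
\end{equation}

Suppose first that $R(\ell)>0$. Then $s\ne t$, and $R(\ell+1)\ge2$ by \eqref{eq:O}. By \eqref{eq:newy}, $s$ is not $y$-low in $fb$, so $f^*$ still acts on $t$. In $f^*b$, the row $t$ either has length at most $\ell$ or, by the mirror of \eqref{eq:newy}, is not $x$-low. So $f$ still acts on $s$, and (P) applies.

Now suppose that $R(\ell)=0$. All $a$-rows of length $\ell$ are then $x$-low and $y$-low, so $k_t=\ell$. By \eqref{eq:O}, $R(\ell+1)\ge1$. There are three cases.
\begin{enumerate}
\item $R(\ell+1)\ge2$, and there are two $a$-rows of length $\ell$. This includes $\ell=0$. Take $s\ne t$. By \eqref{eq:newy} and its mirror, (P) applies.

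\item $R(\ell+1)=1$. By \eqref{eq:O} and \eqref{eq:second}, $R(\ell+2)=2$ and $N(\ell+1)=N'(\ell+1)=0$. In either order, both operators act on $s$. It ends with length $\ell+2$ and vacancy number $p_a(\ell+2)-4$, so its labels are $(-\eps-1,-\eps^*-1)$. The other labels $x_u$ are changed for $k_u>\ell$ in one order and for $k_u>\ell+1$ in the other. This makes no difference, since $N(\ell+1)=N'(\ell+1)=0$.

\item $R(\ell+1)\ge2$ and $N(\ell)=1$. By \eqref{eq:second}, $R(\ell+1)=2$ and $R(\ell-1)=N'(\ell)=0$. Let $v$ be a next shorter $a$-row. Then $R=0$ on $[k_v,\ell]$, and $N'(k)=0$ for $k_v<k\le\ell$. In either order, the first operator acts on $s$ and the second on $v$. Their final vacancy numbers are $p_a(\ell+1)-4$ and $p_a(k_v+1)-2$, so both end with labels $(-\eps-1,-\eps^*-1)$. The other labels $x_u$ are changed for $k_u>\ell$ in one order and for $k_u>k_v$ in the other. Again this makes no difference.\qedhere
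\end{enumerate}
\end{proof}

Call a configuration \textit{null} if all its labels are $0$ and every $\gamma_h(F)$ lies in the radical of the form. A null configuration is a root skep, since $E=E^*=q\ge0$. In finite type, only the empty configuration is null. In affine type, $\gamma_h(F)=n_h\delta$ with $n_1\ge n_2\ge\cdots$, so there are $\operatorname{par}(n)$ null configurations of size $n\delta$.

\begin{thm}\label{thm:crystal}
The set of root skeps is a disjoint union of copies of $B(\infty)$, one for each null configuration $b_0$, with weights shifted by $\wt(b_0)$. This identification respects $\eps_a$ and $\eps_a^*$, and Kashiwara's involution is $z\mapsto-z$.
\end{thm}

\begin{proof}
Suppose that $\eps_a(b)=0$ for all $a$, that is, all $x_s\ge0$. By Lemma \ref{lem:complement},
\[
0=E(F)=q(F)+\sum_sd_sx_s.
\]
So $q(F)=0$ and all $x_s=0$. Then all vacancy numbers vanish, and $b$ is null. By symmetry, the same holds if all $\eps_a^*(b)=0$. Thus, by Corollary \ref{cor:closed}, every root skep can be raised to a null one using only the $e_a$, or using only the $e_a^*$.

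We claim that every way of raising $b$ to a null configuration, using both kinds of operators, has the same endpoint. Induct on $\sum_sk_s$. If $b$ is not null, operators of both kinds apply to it. So it suffices to show that $b'=e_ab$ and $e_{a'}^*b$ have the same endpoint whenever both are nonzero.

If $a=a'$ and $\kappa_a(b')=0$, they are equal by (b). Otherwise $\eps_{a'}^*(b')=\eps_{a'}^*(b)>0$, by Definition \ref{def:f} or by (c). So $b'=f_{a'}^*b''$ for a root skep $b''$. If $a=a'$, then (b) and (c) give $\kappa_a(b')=\max(\kappa_a(b'')-1,0)$, so $\kappa_a(b'')\ge2$. By (a) or (d), $b=f_{a'}^*f_ab''$. Hence $b'$ and $e_{a'}^*b$ can both be raised to $b''$. This proves the claim.

The root skeps with endpoint $b_0$ therefore form a highest weight crystal for both structures, with highest element $b_0$. Shifting weights by an element of the radical does not change $\kappa_a$. So Theorem \ref{thm:TW} applies, by Lemma \ref{lem:bicrystal}. Finally, $z\mapsto-z$ fixes $b_0$ and exchanges $f_a$ with $f_a^*$, so it is $*$.
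\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:affine}]
We recall two facts from \cite{Kas95}. The crystal $B(\mu)$ is the set of $b\in B(\infty)$ with $\eps_i^*(b)\le\mu_i$ for all $i$, with weights shifted by $\mu$ and with the same $\eps_i$. The irreducible summands of $V_\lambda\otimes V_\mu$ correspond to the $b\in B(\mu)$ with $\eps_i(b)\le\lambda_i$ for all $i$. Thus
\[
c_{\lambda,\mu}^\nu=\#\{b\in B(\infty):\wt(b)=\nu-\lambda-\mu,\ \eps_i(b)\le\lambda_i\text{ and }\eps_i^*(b)\le\mu_i\text{ for all }i\}.
\]
For a root skep, these inequalities say that $x_s\ge-\lambda_s$ and $y_s\ge-\mu_s$. By Theorem \ref{thm:crystal}, each null configuration of size $\beta$ contributes $c_{\lambda,\mu}^{\nu+\beta}$ to $|\Skep_{\lambda,\mu}^\nu|$.
\end{proof}

\begin{remark}
Kamnitzer--Tingley \cite{KT09} showed that the Henriques--Kamnitzer commutor acts on highest weight elements by Kashiwara's involution. So on root skeps of finite type, the commutor is $z\mapsto-z$.
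\end{remark}

\section{More factors and Schur log-concavity}

In this section, $\g$ is simple and simply laced.

\subsection{Kirillov--Reshetikhin factors}

Give an $L$-rigged configuration of size $\beta$ the weight $\sum_{(i,r)\in L}r\omega_i-\beta$. Call it \textit{highest} if all $x_s\ge0$ and all $y_s\ge0$. By \eqref{eq:concave}, all its vacancy numbers are then nonnegative. We use two known results.

\begin{thm}[\cite{Nak03,DFK08}]\label{thm:fermionic}
The multiplicity of $V_\nu$ in $\bigotimes_{(i,r)\in L}W_r^{(i)}$ is the number of highest $L$-rigged configurations of weight $\nu$.
\end{thm}

\begin{thm}[{\cite[Theorem 3.7]{Sch06}}]\label{thm:schilling}
Start from a highest $L$-rigged configuration of weight $\nu$ and apply the operators $f_a$, declaring the result to be $0$ when some label $y$ becomes negative. The resulting graph is the crystal $B(\nu)$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:KR}]
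Let $\mathcal B_\mu$ be the set of $L$-skeps with all $y_s\ge-\mu_s$. Let $L'$ be $L$ together with $\mu_i$ copies of $(i,1)$ for each $i$. With the labels $y_s'=y_s+\mu_s\ge0$, the elements of $\mathcal B_\mu$ are $L'$-rigged configurations. Write $p_a'$ for their vacancy numbers.

We first check that $\mathcal B_\mu$ is closed under $e_a$. Let $e_a$ act on a row $s$ of length $\ell$, and put $g(k)=p'_a(k)+\eps_a$. Only the label $y_s'$ can become negative, and for $\ell\ge2$ its new value is $g(\ell-1)-1$. We have $g(\ell)=y_s'\ge0$. The next shorter $a$-row $t$, which may be empty, is not $x$-low, so $g(k_t)\ge1$. By \eqref{eq:concave}, $g(\ell-1)>0$, as required.

So every element of $\mathcal B_\mu$ can be raised inside $\mathcal B_\mu$ to a highest $L'$-rigged configuration. By Corollary \ref{cor:closed} and Theorem \ref{thm:schilling}, $\mathcal B_\mu$ is the crystal of a finite-dimensional module $U_\mu$. The tensor product rule for crystals gives
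\begin{equation}\label{eq:oneside}
|\Skep_{\lambda,\mu}^\nu(L)|=[V_\lambda\otimes U_\mu:V_\nu].
\end{equation}
Now we use the symmetry between $x$ and $y$. Two applications of \eqref{eq:oneside} give
\[
[U_\mu:V_\nu]=|\Skep_{0,\mu}^\nu(L)|=|\Skep_{\mu,0}^\nu(L)|=[V_\mu\otimes U_0:V_\nu].
\]
So $U_\mu\cong V_\mu\otimes U_0$. Finally, since $q\ge0$, every highest $L$-rigged configuration is an $L$-skep. Hence $U_0\cong\bigotimes_{(i,r)\in L}W_r^{(i)}$ by Theorem \ref{thm:fermionic}.
\end{proof}

\subsection{The injection}

\begin{proof}[Proof of Theorem \ref{thm:log}]
Let $L=\{(i,\mu_i)\}_{i\in I}$ and $\ti L=\{(i,\mu_i+\xi_i)\}_{i\in I}$. By Theorem \ref{thm:KR}, it suffices to give an injection
\[
\Skep_{\lambda+\xi,0}^\nu(L)\longrightarrow\Skep_{\lambda,0}^\nu(\ti L)
\]
for each $\nu$. The frames on the two sides have the same size. We keep the frame and the labels $y$, and put
\[
\ti x_s=x_s+\min(k_s,\mu_s+\xi_s)-\min(k_s,\mu_s).
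\]
This is an injective map to $\ti L$-rigged configurations. It preserves $E^*$ and weakly increases $E$, so its values are $\ti L$-skeps.

It remains to check that $\ti x_s\ge-\lambda_s$. By \eqref{eq:single}, we have $x_s\ge-\min(k_s,\lambda_s+\xi_s)$. Since either $\xi_s=0$ or $\lambda_s\ge\mu_s$, concavity of $r\mapsto\min(k_s,r)$ gives
\[
\min(k_s,\mu_s+\xi_s)-\min(k_s,\mu_s)\ge\min(k_s,\lambda_s+\xi_s)-\min(k_s,\lambda_s).
\]
Therefore $\ti x_s\ge-\min(k_s,\lambda_s)\ge-\lambda_s$.
\end{proof}

\section{Applications}\label{sec:app}

In this section, $\g$ is any simple Lie algebra and $L=\emptyset$.

\subsection{Levi branching}

\begin{cor}\label{cor:levi}
Let $\mathfrak l$ be the Levi subalgebra with simple roots indexed by $J\subseteq I$. The multiplicity in $V_\mu$ of the irreducible $\mathfrak l$-module of highest weight $\eta$ is the number of root skeps of size $\mu-\eta$ with $y_s\ge-\mu_s$ for all $s$, and $x_s\ge0$ whenever $c(s)\in J$.
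\end{cor}

\begin{proof}
The multiplicity counts the $b\in B(\mu)$ of weight $\eta$ with $\eps_j(b)=0$ for all $j\in J$. Now apply Theorem \ref{thm:crystal}.
\end{proof}

For $J=\emptyset$, this is a formula for weight multiplicities.

\subsection{Symmetric and exterior squares}

\begin{cor}\label{cor:square}
Let $2\lambda-\nu$ be a sum of $n$ simple roots. Let $A=|\Skep_{\lambda,\lambda}^\nu|$, and let $A_0$ be the number of its elements fixed by $z\mapsto-z$. Then
\[
[S^2V_\lambda:V_\nu]=\frac{A+(-1)^nA_0}2,\qquad[\Lambda^2V_\lambda:V_\nu]=\frac{A-(-1)^nA_0}2.
\]
\end{cor}

\begin{proof}
Let $U=U(\mathfrak n^-)$, with Chevalley generators $Y_i$, and let $v\in V_\lambda$ be a highest weight vector. The map $u\mapsto v\otimes uv$ induces an isomorphism
\[
U\Big/\sum_i\big(UY_i^{\lambda_i+1}+Y_i^{\lambda_i+1}U\big)\ \cong\ (V_\lambda\otimes V_\lambda)\big/\mathfrak n^-(V_\lambda\otimes V_\lambda).
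\]
The weight $\nu$ part of the right side is the multiplicity space of $V_\nu$. Exchanging the two factors corresponds to the antipode of $U$. In this weight, the antipode is $(-1)^n$ times the anti-automorphism $*$ fixing each $Y_i$.

By \cite{Kas93,Kas95}, the left side has a basis consisting of the global basis elements $G(b)$ with $\eps_i(b),\eps_i^*(b)\le\lambda_i$ for all $i$, and $G(b)^*=G(b^*)$. By Theorem \ref{thm:crystal}, exchanging the factors therefore has trace $(-1)^nA_0$ on the multiplicity space.
\end{proof}

\begin{example}
In Example \ref{ex:D4}, $n=5$ and only the last root skep is fixed. So $V_{2\rho-\theta}$ occurs $6$ times in $S^2V_\rho$ and $7$ times in $\Lambda^2V_\rho$.
\end{example}

\subsection{Horn's problem}

Write the sum of the positive roots as $2\rho=\sum_ir_i\alpha_i$. The next lemma shows that, for a fixed $\g$, Theorem \ref{thm:main} involves a bounded number of variables and inequalities.

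\begin{lemma}\label{lem:rows}
A root skep has at most $r_i$ nonempty rows of color $i$.
\end{lemma}

\begin{proof}
Let $\gamma=\gamma_1(F)$, and let $s$ be a shortest nonempty $i$-row. Then
\[
0\le\cut(\{s\})\le-k_s(\alpha_i,\gamma-\alpha_i),
\]
so $\langle\gamma,\alpha_i^\vee\rangle\le2$. This also holds if there is no such row. Hence $2\rho-\gamma$ is dominant, and its coefficients in the simple roots are nonnegative.
\end{proof}

For real dominant $\lambda,\mu,\nu$, define a \textit{real root skep} as follows. It has $r_i$ rows of color $i$, with weakly decreasing real lengths $k_s\ge0$ and with size $\lambda+\mu-\nu$. Its labels $z_s$ are real and satisfy \eqref{eq:cut} and \eqref{eq:box}. Let $\mathcal O_\lambda$ be the coadjoint orbit through $\lambda$ of the compact form of $\g$.

\begin{cor}\label{cor:horn}
The real root skeps $(\lambda,\mu,\nu,k,z)$ form a rational convex polyhedral cone. We have $\mathcal O_\nu\subseteq\mathcal O_\lambda+\mathcal O_\mu$ if and only if there is a real root skep for $(\lambda,\mu,\nu)$. If $\lambda=\mu$, it can be taken to have $z=0$.
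\end{cor}

\begin{proof}
If $s,t$ have the same color, then $-Q_{st}$ is linear in $k$, since their order is fixed. Otherwise it is a nonnegative multiple of $\min(k_s,k_t)$. So the right sides of \eqref{eq:cut} and \eqref{eq:box} are concave and piecewise linear, which proves the first claim.

By Lemma \ref{lem:rows}, every element of $\Skep_{\lambda,\mu}^\nu$, padded with empty rows, is a point of the cone. Conversely, every rational point of the cone has a positive multiple with integral weights and with even $k$ and $z$. This multiple satisfies the parity condition. So the projection of the cone is generated by the triples with $c_{\lambda,\mu}^\nu>0$. The cone they generate is the set of triples with $\mathcal O_\nu\subseteq\mathcal O_\lambda+\mathcal O_\mu$; see \cite{Kum14}. For the last claim, average $z$ and $-z$.
\end{proof}

\section{Final remarks}\label{sec:final}

Speyer's proof of Conjecture \ref{conj} in type A has two ingredients: a model with convex fibers that respect commutativity, and the $L$-convexity of these fibers. Theorem \ref{thm:main} supplies the first in every type. We have no substitute for the second, and we do not claim that the conjectured inequality holds for each frame separately. The difficulty is visible in the proof of Theorem \ref{thm:log}. When weight moves into a Kirillov--Reshetikhin factor, the labels $x$ increase while the labels $y$ stay fixed. When it moves into a second irreducible factor, some labels $y$ must decrease, and $E^*$ can become negative.

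Lemma \ref{lem:exchange} holds for every symmetrizable Kac--Moody algebra, but our description of the highest elements uses $q\ge0$. It would be interesting to find conditions that single out the component of the empty configuration in indefinite type.

Finally, it would be interesting to find a direct bijection between root skeps of type A and the skeps and peelable tableaux of \cite{Spe26,LN26}.

\end{document}
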